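\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bq}{/\!\!/}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fc}{\mathfrak{c}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Obstructions for vector bundles over biquotients]{Obstructions to non-negative curvature on vector bundles over biquotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a vector bundle over $\CC P^2\#\CC P^2$ admits a complete metric of non-negative sectional curvature whose soul has a non-zero Killing field if and only if it is a biquotient vector bundle. It follows that any non-negatively curved metric on the tangent bundle of $\CC P^2\#\CC P^2$ has finite isometry group, and that the equivariant converse to the Soul Theorem fails, even stably, over a simply connected manifold. We prove the same classification in all dimensions for torus quotients of products of $3$-spheres with torus-invariant souls. With no symmetry assumption, we find a $5$-dimensional biquotient fibering over the circle whose vertical tangent bundle admits no complete metric of non-negative curvature.
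\end{abstract}

\maketitle

\section{Motivation and results}

By the Soul Theorem of Cheeger and Gromoll \cite{CG72}, an open manifold with a complete metric of non-negative sectional curvature is diffeomorphic to the normal bundle of a closed totally geodesic submanifold, its soul. Conversely, one asks whether every vector bundle over a closed non-negatively curved manifold carries such a metric. Counterexamples with infinite fundamental group were found by \"Ozaydin and Walschap \cite{OW94} and by Belegradek and Kapovitch \cite{BK01,BK03}. Over simply connected manifolds no counterexample is known, and there are many existence results, some of them valid only after adding a trivial bundle \cite{Ri78,GZ00,GZ11,GZ21,AGZ22,Sh26}. These results rest on actions of compact Lie groups. Throughout, metrics are complete and curvature means sectional curvature.

The basic examples are the \emph{biquotient vector bundles} $G\times_HV\to G\bq H$, where $V$ is a representation of $H$. Albanese, DeVito and Gonz\'alez-\'Alvaro \cite{ADG21} showed that the tangent bundle of a biquotient need not be of this form. Their smallest example is
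$$N:=\CC P^2\#\CC P^2,$$
and they single out the existence of a non-negatively curved metric on $TN$ as an open problem. Their results exclude one construction. The goal of this article is to show that failing to be a biquotient vector bundle can obstruct the metric itself.

Let $Z=(S^3)^m\subseteq\CC^{2m}$, with the coordinatewise action of $T^{2m}$. If a subtorus $T\subseteq T^{2m}$ acts freely, then $Z/T$ is a simply connected biquotient. Totaro \cite{To02} showed that $N$ has such a presentation with $m=2$. Our main result refers to this presentation.

\begin{theorem}\label{thm:killing}
Let $\xi$ be a real vector bundle of positive rank over $\CC P^2\#\CC P^2$. The total space of $\xi$ admits a non-negatively curved metric whose soul has a non-zero Killing field if and only if $\xi$ is a biquotient vector bundle.
\end{theorem}

The soul is not assumed to be the zero section, the Killing field is not assumed to extend to the total space, and there is no upper curvature bound. The metrics on $N$ constructed by Cheeger \cite{Ch73} and Totaro have Killing fields, so none of them occurs as the metric of a soul in $TN$. More generally, we have the following.

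\begin{corollary}\label{cor:tangent}
If $T(\CC P^2\#\CC P^2)$ admits a non-negatively curved metric, then both this metric and its soul have finite isometry group.
\end{corollary}

For other bundles the obstruction survives stabilization. We orient $N$ so that its intersection form is positive definite, and identify $H^4(N;\ZZ)$ with $\ZZ$.

\begin{corollary}\label{cor:stable}
If $p_1(\xi)<0$, then for no $k\geq0$ does the total space of $\xi\oplus\RR^k$ admit a non-negatively curved metric whose soul has a non-zero Killing field. In particular, for every non-trivial circle action on $N$ and every representation $W$ of the circle, the manifold $\Lambda^2_-TN\times W$ admits no invariant metric of non-negative curvature.
\end{corollary}

In contrast, every equivariant vector bundle over a closed homogeneous space, or over a cohomogeneity one manifold with singular orbits of codimension $2$, has an invariant metric of non-negative curvature \cite{GZ00,AGZ22}.

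With more symmetry, the classification holds in all dimensions.

\begin{theorem}\label{thm:torus}
Let $M=(S^3)^m/T$ be as above. A vector bundle $\xi$ of positive rank over $M$ occurs as the normal bundle of a soul $(M,g)$, for some metric $g$ invariant under $T^{2m}/T$, if and only if $\xi$ is a biquotient vector bundle.
\end{theorem}

By Wiemeler's classification \cite{Wi15}, this covers every simply connected soul of dimension $2m$ with $b_2=m$ which has an effective isometric $T^m$-action with a fixed point. The theorem excludes the tangent bundles of the $6$-dimensional biquotients $R(p)$, with $p\geq4$ even, from \cite[Section~5.3]{ADG21}. It also applies to homogeneous spaces. For instance, a $T^8$-invariant soul $(S^3)^4$ has trivial normal bundle, although there are infinitely many stable classes of vector bundles over $(S^3)^4$.

Our last result has no symmetry assumption. Complex conjugation on $S^3\times S^3$ induces an involution $\tau$ of $N$. Set
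$$B:=(N\times S^1)/\langle(\tau,-1)\rangle=(S^3\times S^3\times S^1)\bq(T^2\rtimes\ZZ_2).$$
This is a biquotient, because complex conjugation on $S^3=Sp(1)$ is conjugation by $j$. It fibers over the circle with fiber $N$.

\begin{theorem}\label{thm:vertical}
The total space $(TN\times S^1)/\langle(d\tau,-1)\rangle$ of the vertical tangent bundle of $B$ admits no metric of non-negative curvature.
\end{theorem}

The obstructions in \cite{BK01,BK03} detect bundles which do not come from the simply connected factor in any finite cover. They do not apply here, since the double cover is $TN\times S^1$.

We do not decide whether $TN$ itself admits a non-negatively curved metric, and the converse to the Soul Theorem remains open for simply connected souls without symmetry. The Killing field in Theorem~\ref{thm:killing} plays the same role as in the theorem of Hsiang and Kleiner \cite{HK89}. There it cannot be dispensed with, according to recent work of Brendle and Hung \cite{BH26}.

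Let us outline the proofs. It is known that the normal connection of a soul is flat on planes of zero curvature. The main new ingredient is Proposition~\ref{prop:split}: flatness along one particular family of cubes in $Z$ forces the structure group to reduce to a torus. For Theorem~\ref{thm:torus}, the cubes are horizontal lifts of the orbit space. For Theorem~\ref{thm:killing}, they come from the equality case of the angle count in \cite{HK89,SY94}. That equality case was analyzed for isolated fixed points by Grove and Wilking \cite[Section~4]{GW14}, whose argument we follow. We show that for $N$ it always produces flat rectangles, also when there is a fixed sphere. In Theorem~\ref{thm:vertical}, the fundamental group provides an isometry whose fixed point set is flat, and this contradicts the parity of the index of a twisted Dirac operator.

\textbf{Organization of the article.} Section~\ref{sec:structure} contains background on souls and the structure result for their normal holonomy. We prove Theorem~\ref{thm:torus} in Section~\ref{sec:torus}, and Theorem~\ref{thm:killing} with its corollaries in Section~\ref{sec:killing}. Section~\ref{sec:index} contains the proof of Theorem~\ref{thm:vertical}.

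\section{Background and the normal holonomy of a soul}\label{sec:structure}

\subsection{Definitions and notation}

We call a real vector bundle \emph{split} if it is a Whitney sum of complex line bundles and a trivial bundle. Equivalently, its structure group reduces to a torus. This property is invariant under homotopy equivalences of the base. Since $Z$ is $2$-connected, every complex line bundle over $Z/T$ is associated to a character of $T$. Hence the biquotient vector bundles over $Z/T$ are exactly the split ones, as in \cite[Proposition~5.1]{ADG21}.

Give $Z\times_TV$ the metric induced by the round metrics on the spheres and a flat metric on $V$. The zero section is then a soul, and $T^{2m}/T$ acts on it isometrically. This proves the ``if'' parts of Theorems~\ref{thm:killing} and~\ref{thm:torus}.

A metric connection on a Euclidean vector bundle over a Riemannian manifold is \emph{admissible} if its curvature form vanishes on every $2$-plane of zero sectional curvature. The next lemma is known (compare \cite{OW94,Ta03}), and we include the short proof.

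\begin{lemma}\label{lem:admissible}
The normal connection of a soul is admissible.
\end{lemma}

\begin{proof}
Regard the ambient curvature tensor as a symmetric bilinear form $R$ on bivectors. Let $X,Y$ be tangent and $U,V$ normal to the soul. Mixed planes have zero curvature by \cite[Theorem~3.1]{CG72}. Polarizing this fact and using the Bianchi identity gives
$$R(X\wedge Y,U\wedge V)=2R(X\wedge V,U\wedge Y).$$
Suppose $X,Y$ span a plane of zero curvature, and let $\omega_t=(X+tU)\wedge(Y+tV)$. Since the soul is totally geodesic,
$$0\leq R(\omega_t,\omega_t)=3t^2R(X\wedge Y,U\wedge V)+O(t^3).$$
Replacing $V$ by $-V$ shows that $R(X\wedge Y,U\wedge V)=0$. By the Ricci equation, the normal curvature vanishes on $X\wedge Y$.
\end{proof}

We also need to compare the normal bundle of a soul with the given bundle.

\begin{lemma}\label{lem:classes}
Let $\xi$ be an oriented vector bundle over a closed oriented manifold $M$. Let $S$ be a soul of a non-negatively curved metric on its total space, with normal bundle $\nu$, and let $h\colon S\to M$ be the homotopy equivalence given by the bundle projection. Then
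$$TS\oplus\nu\cong h^*(TM\oplus\xi),\qquad w(\nu)=h^*w(\xi),\qquad e(\nu)=\pm h^*e(\xi).$$
If $M$ is simply connected of dimension $4$, then $\nu\cong h^*\xi$.
\end{lemma}

\begin{proof}
Both sides of the first formula are the restriction to $S$ of the tangent bundle of the total space. The second formula follows from the homotopy invariance of the Stiefel--Whitney classes of closed manifolds. Up to sign, $S$ and the zero section are homologous, so they have the same Poincar\'e dual. Restricting this class to $S$ gives the third formula.

If $M$ is simply connected of dimension $4$, the signature theorem gives $p_1(TS)=h^*p_1(TM)$, and so $p_1(\nu)=h^*p_1(\xi)$. By Dold and Whitney \cite{DW59}, an oriented vector bundle of given rank over a closed simply connected $4$-manifold is determined by $w_2$, $w_4$, $p_1$ and $e$.
\end{proof}

\subsection{Structure results}

Let $I=[0,\pi/2]$. For $z=(z_0,z_1)\in T^2$, the curve
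$$c_z(r)=(z_0\cos r,\,z_1\sin r),\qquad r\in I,$$
is called a \emph{meridian} of $S^3$. For $z\in T^{2m}$, the product of the corresponding meridians is a map $c_z\colon I^m\to Z$, called a \emph{cell}. The cells together define a quotient map $c\colon T^{2m}\times I^m\to Z$.

\begin{definition}
A map $f$ from $Z$ to a Riemannian manifold $S$ is \emph{flat on cells} if $f\circ c$ is smooth and each $f\circ c_z$ is an immersion whose tangent $2$-planes all have zero curvature in $S$.
\end{definition}

\begin{proposition}\label{prop:split}
Let $T\subseteq T^{2m}$ be a subtorus acting freely on $Z$. Let $f\colon Z\to S$ be $T$-invariant and flat on cells, and let $\bar f\colon Z/T\to S$ be the induced map. If $\nu\to S$ has an admissible connection, then $\bar f^*\nu$ is split.
\end{proposition}

The proof reduces to a topological statement about a single factor. We use the local triviality and the homotopy invariance of equivariant principal bundles \cite[Section~I.8]{tD87}.

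\begin{lemma}\label{lem:S3}
Let a torus $T$ act on $S^3$ through a homomorphism $(\chi_0,\chi_1)\colon T\to T^2$, and let $L$ be a compact Lie group. Every $T$-equivariant principal $L$-bundle $P\to S^3$ has a $T$-invariant reduction to a torus in $L$.
\end{lemma}

\begin{proof}
The group $T_0=\ker\chi_0\cap\ker\chi_1$ acts on each fiber through a homomorphism $\rho\colon T_0\to L$, whose conjugacy class is constant. The set of $p\in P$ with $tp=p\rho(t)$ for all $t\in T_0$ is a $T$-invariant reduction to the centralizer of $\rho$. Since $T$ is connected and $S^3$ is simply connected, a component of this set is a $T$-invariant reduction to a connected group. We may therefore assume that $L$ is connected and that $\rho(T_0)$ is central.

Let $C\subseteq L$ be a maximal torus. Then $T_0$ acts trivially on $P/C$, and we must find an equivariant section of $P/C\to S^3$. If $T=T_0$, any section will do, and one exists because $\pi_2(L)=0$. So assume $T\neq T_0$.

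Consider the circle $A_0=S^1\times\{0\}$. Its points have isotropy group $\ker\chi_0$, which is the product of a torus and a cyclic group. Any homomorphic image of this group in $L$ lies in a maximal torus, and hence has a fixed point in $L/C$. If $\chi_0$ is non-trivial, then $A_0$ is an orbit, and the fixed point gives an equivariant section over $A_0$. If $\chi_0$ is trivial, then $P|_{A_0}$ reduces to the centralizer of a torus, which is connected. In that case $P|_{A_0}$ is equivariantly a product, and again there is an equivariant section. The same holds over $A_1=\{0\}\times S^1$.

These sections extend to invariant tubular neighborhoods of $A_0$ and $A_1$. On the complement, $T/T_0$ acts freely, with quotient an interval or an annulus. Since $L/C$ is connected and simply connected, the section extends over all of $S^3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:split}]
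Write $E_x=\nu_{f(x)}$, so that $E_{tx}=E_x$ for $t\in T$. An \emph{$i$-segment} is a path in $Z$ whose $i$-th coordinate runs along an arc of a meridian, in either direction, while the other coordinates are constant. An \emph{edge path} is a finite concatenation of segments. For an edge path $\gamma$, let $\Pi_\gamma$ be parallel transport along $f\circ\gamma$. Then $\Pi_{t\gamma}=\Pi_\gamma$ for $t\in T$.

Let $o\in Z$ be the point all of whose coordinates are $(1,0)$. In one factor, we join $(1,0)$ to $c_z(r)$ by following $c_{(1,1)}$, then $c_{(z_0,1)}$ backwards, and then $c_z$. Doing this in one factor after another gives edge paths whose images in $S$ depend smoothly on $(z,r)$. Since $c$ is a quotient map, these paths show that all the bundles and identifications defined below by parallel transport are continuous.

\emph{Step 1: commuting holonomy groups.} An $i$-segment followed by a $j$-segment, with $i\neq j$, spans a rectangle in a single cell. The pulled back connection is flat on that cell. Hence the two moves can be made in the opposite order without changing the parallel transport.

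Let $H_i(x)\subseteq O(E_x)$ be the closure of the group of transports along loops at $x$ made of $i$-segments, and let $\fh_i(x)$ be its Lie algebra. By reordering segments we obtain:
\begin{enumerate}
\item[(a)] $H_i(x)$ and $H_j(x)$ commute for $i\neq j$;
\item[(b)] the transport along a closed edge path at $x$ lies in the product of those $H_j(x)$ for which the path contains a $j$-segment;
\item[(c)] $\Pi_\gamma H_i(x)\Pi_\gamma^{-1}=H_i(y)$ for every edge path $\gamma$ from $x$ to $y$.
\end{enumerate}
Moreover, $H_i(tx)=H_i(x)$ for $t\in T$. Put $H=H_1(o)\cdots H_m(o)$.

\emph{Step 2: a first reduction.} The transports along edge paths from $o$ to points of the orbit $T\cdot o$ form a subgroup of $O(E_o)$. Indeed, if $\gamma$ ends at $to$ and $\delta$ ends at $so$, then $\gamma$ followed by $t\delta$ ends at $tso$ and has transport $\Pi_\delta\Pi_\gamma$. Let $K$ be the closure of this subgroup. By (c), $K$ normalizes each $H_i(o)$. Since $T$ is abelian, a commutator of two such transports is the transport along a closed edge path. So $K/H$ is abelian by (b).

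For $x\in Z$, let $Q_x=\Pi_\gamma K$, where $\gamma$ is any edge path from $o$ to $x$. This does not depend on $\gamma$, and $Q_{tx}=Q_x$. Thus $Q$ is a $T$-invariant reduction of $f^*\nu$ to $K$.

\emph{Step 3: fields of Cartan subalgebras.} Fix $i$. The isomorphisms $\Ad_q\colon\fh_i(o)\to\fh_i(x)$, for $q\in Q_x$, form a $T$-equivariant principal bundle $P_i\to Z$. Its group $L_i$ is the image of $K$ in $\operatorname{Aut}(\fh_i(o))$.

If $x$ and $y$ have the same $i$-th coordinate, then transport along an edge path without $i$-segments identifies the fibers of $P_i$ over $x$ and $y$. By (a) and (b), this identification is independent of the path. It is also $T$-equivariant. Hence $P_i$ is the pullback of a $T$-equivariant principal bundle over the $i$-th factor $S^3$.

By Lemma~\ref{lem:S3}, $P_i$ has a $T$-invariant reduction to a torus in $L_i$. This torus acts by inner automorphisms on the semisimple part of $\fh_i(o)$, so it preserves a Cartan subalgebra $\fc_i\subseteq\fh_i(o)$. We obtain a continuous $T$-invariant field of Cartan subalgebras $\mathfrak t_i(x)\subseteq\fh_i(x)$.

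\emph{Step 4: reduction to a torus.} The group $H_i(o)$ acts transitively on the Cartan subalgebras of $\fh_i(o)$, and trivially on $\fh_j(o)$ for $j\neq i$. Therefore the frames $q\in Q_x$ with $\Ad_q\fc_i=\mathfrak t_i(x)$ for all $i$ form a $T$-invariant reduction to
$$K'=\{k\in K:\Ad_k\fc_i=\fc_i\text{ for all }i\}.$$
The Lie algebra of $K'\cap H$ is $\fc_1+\dots+\fc_m$, which is abelian, and $K'/(K'\cap H)$ is abelian. So the compact group $K'$ has solvable Lie algebra, and its identity component is a torus. The reduction descends to $Z/T$. As $Z/T$ is simply connected, $\bar f^*\nu$ reduces to that torus.
\end{proof}

\section{Obstructions using torus actions}\label{sec:torus}

The ``only if'' part of Theorem~\ref{thm:torus} follows from Lemma~\ref{lem:admissible}, Proposition~\ref{prop:split} and the next result.

\begin{proposition}
Let $M=Z/T$ carry a non-negatively curved metric invariant under $\bar T=T^{2m}/T$. Then there is a $T$-invariant map $f\colon Z\to M$ which is flat on cells and induces a homeomorphism $Z/T\to M$.
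\end{proposition}

\begin{proof}
As a stratified space, $\Omega=M/\bar T$ is the cube $I^m$. Over the interior of a face of codimension $j$, the slice representation is the standard representation of $T^j$ on $\CC^j\oplus\RR^{m-j}$, which is polar. Lytchak and Thorbergsson \cite[Theorem~1.1]{LT10} proved that an isometric action with polar slice representations has a smooth Riemannian orbifold as its quotient. Here the local groups are the groups $\ZZ_2^j$ generated by coordinate reflections.

Glue $2^m$ copies of $\Omega$ along their facets, in the way a torus is obtained by reflecting a cube. The result is a smooth Riemannian manifold homeomorphic to $T^m$. It has non-negative curvature by the Gray--O'Neill formula, so it is flat by the splitting theorem \cite{CG71}. Thus $\Omega$ is a compact chamber of a right-angled reflection group of $\RR^m$, that is, a Euclidean box.

Applying the Gray--O'Neill formula again, we see that over the interior of $\Omega$ the horizontal planes have zero curvature and the horizontal distribution is integrable. A leaf is the image of a section $s$ over the interior of $\Omega$, and $s$ is a totally geodesic isometric immersion. If $q$ is the center of $\Omega$, then $s(q+v)=\exp_{s(q)}(ds_q v)$. This formula extends $s$ smoothly to all of $\Omega$, with the same properties.

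Rescale the coordinates of the box to identify it with $I^m$, respecting the facets, and put $f(c_z(r))=z\cdot s(r)$. This is well defined, because the coordinate circle of $T^{2m}$ that collapses in $Z$ over a facet fixes all points of $M$ over that facet. The map $f$ is flat on cells. The induced map $Z/T\to M$ is equivariant, is bijective on orbit spaces and preserves isotropy groups, so it is a homeomorphism.
\end{proof}

\section{Obstructions using a single Killing field}\label{sec:killing}

In the first two subsections, $S$ is a closed non-negatively curved manifold which is homotopy equivalent to $N$ and has a non-zero Killing field. It then has an effective isometric circle action. The quotient $X=S/S^1$ is an Alexandrov space of non-negative curvature, and distances between fixed points are the same in $S$ and in $X$.

\subsection{The fixed points}

At an isolated fixed point $p$, the circle acts with coprime weights $a_p,b_p\geq1$. The space of directions of $X$ at $p$ is the corresponding quotient $\Sigma_{a_p,b_p}=S^3/S^1$. The next two lemmas are essentially contained in \cite{HK89} and \cite[Section~4]{GW14}.

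\begin{lemma}\label{lem:directions}
The space $\Sigma_{a,b}$ has diameter at most $\pi/2$, and the three distances between any three of its points add up to at most $\pi$. If they add up to $\pi$ and $a,b\geq2$, then one of them is $\pi/2$.
\end{lemma}

\begin{proof}
The metric of $\Sigma_{a,b}$ is
$$dr^2+\frac{\sin^2r\cos^2r}{a^2\cos^2r+b^2\sin^2r}\,d\theta^2,\qquad r\in I,\quad\theta\in\RR/2\pi\ZZ.$$
So the identity map from $\Sigma_{1,1}=S^2(1/2)$ to $\Sigma_{a,b}$ does not increase distances, which gives the first claim.

If $a,b\geq2$, this map strictly decreases the distance between any two points other than the poles with different values of $\theta$. Indeed, it shortens a geodesic along which $\theta$ varies, and a geodesic through a pole becomes a curve through a cone point of angle at most $\pi$. In the case of equality, the three points therefore lie on one arc $\theta=\text{const}$. The sum of their distances is then twice the largest one.
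\end{proof}

We say that points $x_1,\dots,x_4$ \emph{form a rectangle} if, for some $\ell,k>0$,
$$|x_1x_2|=|x_3x_4|=\ell,\qquad|x_1x_4|=|x_2x_3|=k,\qquad|x_1x_3|=|x_2x_4|=\sqrt{\ell^2+k^2}.$$

\begin{lemma}\label{lem:four}
Let $y_1,\dots,y_4$ be distinct points in a non-negatively curved Alexandrov space whose spaces of directions have the form $\Sigma_{a,b}$. Join each pair by a minimal geodesic. Then each of the twelve resulting angles equals its Euclidean comparison angle, and the three angles at each point add up to $\pi$. If one angle is $\pi/2$, then the points form a rectangle in a suitable order.
\end{lemma}

\begin{proof}
Each angle is at least its comparison angle, and the twelve comparison angles add up to $4\pi$. Lemma~\ref{lem:directions} forces equality throughout. Since no angle exceeds $\pi/2$, the comparison triangles are non-degenerate.

Draw the comparison triangle $y_1y_2y_3$ in the plane and attach the other three along its sides. The result is a triangle with $y_1,y_2,y_3$ as the midpoints of its sides. Hence $|y_1y_2|=|y_3y_4|$, $|y_1y_3|=|y_2y_4|$ and $|y_1y_4|=|y_2y_3|$. The last claim follows.
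\end{proof}

\begin{proposition}\label{prop:rectangle}
There are fixed points $x_1,\dots,x_4\in S$ which form a rectangle, with $x_1$ and $x_2$ isolated.
\end{proposition}

\begin{proof}
The fixed point set is orientable, has Euler characteristic $4$ and has total Betti number at most $4$. So it consists of points and $2$-spheres. At an isolated fixed point $p$, let $\epsilon_p=\pm1$ compare the orientation of $S$ with the one given by the positive weights. The signature of $S$ is $\sum\epsilon_p$ \cite{AH70}, and we orient $S$ so that it equals $2$. Hence there are either four isolated fixed points, or two isolated fixed points and a sphere.

\emph{Case 1: four isolated fixed points $p_1,\dots,p_4$.} By Lemmas~\ref{lem:directions} and~\ref{lem:four}, it suffices to find one with both weights at least $2$. Assume for a contradiction that the weights at $p_i$ are $(1,b_i)$ for all $i$.

If $b_i>1$, the component of the fixed point set of $\ZZ_{b_i}$ through $p_i$ is $S^2$ or $\RR P^2$. In the second case, a generator of the isotropy group $\ZZ_{2b_i}$ of the exceptional orbit would reflect the tangent plane and rotate the normal plane. This would reverse the orientation of $S$. So the component is a sphere. It contains exactly one other fixed point $p_j$, and $b_j=b_i$. Thus the points with $b_i>1$ come in pairs with equal weights.

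We may assume that $p_4$ is the only point with negative sign. The localization formula \cite{AB84} gives $\sum\epsilon_p/(a_pb_p)=0$, that is,
$$\frac1{b_4}=\frac1{b_1}+\frac1{b_2}+\frac1{b_3}.$$
So $b_1,b_2,b_3>b_4\geq1$. The three points $p_1,p_2,p_3$ must then be paired among themselves, which is impossible.

\emph{Case 2: two isolated fixed points $p_1,p_2$ and a sphere $F$.} Now $F$ is the boundary of $X$. We use two theorems of Perelman \cite{Pe91} (see also \cite{Pt07}): the distance to $F$ is concave on $X$, and the double $DX$ has non-negative curvature.

Take a minimal geodesic from $p_1$ to $p_2$, of length $\ell$. By Lemma~\ref{lem:directions} and the first variation formula, the distance to $F$ has non-positive derivative at both ends, in the direction into the geodesic. By concavity it is a constant $k$. Let $q_i\in F$ be nearest to $p_i$. The first variation formula now shows that a minimal geodesic $p_iq_i$ makes a right angle with $p_1p_2$.

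Let $\bar p_i\in DX$ be the mirror image of $p_i$. Then $q_i$ is the midpoint of a minimal geodesic $p_i\bar p_i$. Lemma~\ref{lem:four}, applied to $p_1,p_2,\bar p_1,\bar p_2$, gives $|p_2\bar p_1|^2=\ell^2+4k^2$. Comparison for the midpoint $q_1$ yields
$$|p_2q_1|^2\geq\tfrac12\left(|p_2p_1|^2+|p_2\bar p_1|^2\right)-k^2=\ell^2+k^2,$$
and hinge comparison at $p_1$ gives the reverse inequality. In the same way $|p_1q_2|^2=\ell^2+k^2$. Comparison for the midpoint $q_2$ then gives $|q_1q_2|^2\geq|q_1p_2|^2-k^2=\ell^2$.

Finally, let $u,v,w$ be directions at $p_1$ of minimal geodesics to $p_2,q_1,q_2$. We have $\angle(u,v)=\pi/2$, and $\angle(u,w)\geq\arctan(k/\ell)$ by angle comparison. Lemma~\ref{lem:directions} implies $\angle(v,w)\leq\arctan(\ell/k)$, so hinge comparison gives $|q_1q_2|\leq\ell$. Thus $p_1,p_2,q_2,q_1$ form a rectangle.
\end{proof}

\subsection{Flat rectangles}

We now work in $S$ itself, and use the equality case of Toponogov's theorem \cite[Chapter~2]{CE75} in the following form. Suppose two minimal geodesics from $x$ make an angle in $(0,\pi)$, and their endpoints are at the same distance as in the Euclidean hinge. Then $\exp_x$ restricts to a totally geodesic isometric immersion of the corresponding planar triangle in $T_xS$.

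\begin{proposition}\label{prop:map}
Let $Z=S^3\times S^3$. There are a $2$-torus $T\subseteq T^4$ acting freely on $Z$, and a $T$-invariant map $f\colon Z\to S$ which is flat on cells and induces a homotopy equivalence $Z/T\to S$.
\end{proposition}

\begin{proof}
Take $x_1,\dots,x_4$ from Proposition~\ref{prop:rectangle}. Let $U_{ij}\subseteq T_{x_i}S$ be the set of unit initial vectors of minimal geodesics from $x_i$ to $x_j$. These sets are invariant under the circle. By Toponogov's theorem, at each vertex any two directions to the two neighboring vertices make an angle of at least $\pi/2$.

At $x_1$ every orbit of tangent vectors has average zero. It follows that $U_{12}\perp U_{14}$, and that $U_{12}$ and $U_{14}$ are the unit circles of two complementary invariant planes. The same holds for $U_{21}$ and $U_{23}$.

\emph{Step 1: the rectangles.} We claim that for $(u,v)\in U_{12}\times U_{14}$, the map
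$$R_{u,v}\colon[0,\ell]\times[0,k]\to S,\qquad R_{u,v}(s,t)=\exp_{x_1}(su+tv),$$
is a totally geodesic isometric immersion with corners $x_1,\dots,x_4$.

The hinge $(\ell u,kv)$ spans a flat triangle with vertices $x_1,x_2,x_4$. Let $-u'$ and $v'$ be the parallel translates of $u$ and $v$ along its side from $x_1$ to $x_2$. Its hypotenuse is minimal and leaves $x_2$ in the direction
$$w=\cos\theta\,u'+\sin\theta\,v',\qquad\theta=\arctan(k/\ell).$$
By Toponogov's theorem, $w$ makes an angle of at least $\theta$ with every element of the circle $U_{21}$, and equality holds at $u'$. Hence $v'\perp U_{21}$, so $v'\in U_{23}$.

Since $|x_3x_4|=\ell$, the hinge $(kv',\sqrt{\ell^2+k^2}\,w)$ at $x_2$ also spans a flat triangle. The two triangles are the images under $\exp_{x_2}$ of the two halves of the planar rectangle spanned by $\ell u'$ and $kv'$. So $\exp_{x_2}$ is a totally geodesic isometric immersion on this rectangle. Parametrizing it from the corner $x_1$ gives $R_{u,v}$, which proves the claim.

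\emph{Step 2: their sides.} The side $t=0$ of $R_{u,v}$ depends only on $u$, the side $s=0$ only on $v$, and the side $s=\ell$ only on $v'$. The side $t=k$ depends only on the parallel translate $u''\in U_{43}$ of $u$ along the side $s=0$.

For fixed $v$, the vectors $u''$ fill a great circle. All of them make an angle of at least $\pi/2$ with $U_{41}$, so this circle is orthogonal to $U_{41}$. As $U_{41}$ is infinite, it spans at least a plane. The great circle is therefore independent of $v$ and invariant under the action. Call it $C$.

Identify $U_{12},U_{14},U_{23}$ and $C$ isometrically with $S^1\subseteq\CC$. Parallel transport is an isometry, so we can arrange that
$$v'=\varphi(u)\,v,\qquad u''=\psi(v)\,u,\qquad\varphi(1)=\psi(1)=1.$$
The circle acts on each of the four circles by a character, and the characters for $U_{12}$ and $U_{14}$ are non-trivial. Equivariance thus gives $\varphi(\lambda^au)=\lambda^d\varphi(u)$ for all $\lambda\in S^1$, with integers $a\neq0$ and $d$. Hence $\varphi$ is a character, and so is $\psi$. We conclude that
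$$v'=u^ev,\qquad u''=uv^{e'}$$
for some integers $e,e'$. The two sides through $x_3$ determine $R_{u,v}$. So the homomorphism $(u,v)\mapsto(u'',v')$ is injective, which means that $1-ee'=\pm1$.

\emph{Step 3: the map.} Define a surjective homomorphism $\chi\colon T^4\to U_{12}\times U_{14}$ by
$$\chi(z_0,z_1,w_0,w_1)=(u,v)=\left(z_0z_1w_0^{-e'},\ w_0w_1z_0^{-e}\right),$$
and set
$$f(c_z(r),c_w(r'))=R_{\chi(z,w)}\left(2\ell r/\pi,\ 2kr'/\pi\right).$$
The quantities $v,v',u,u''$ do not involve $z_1,z_0,w_1,w_0$, respectively. These are the coordinates which are undetermined when $r=0$, $r=\pi/2$, $r'=0$, $r'=\pi/2$, respectively. Hence $f$ is well defined. It is flat on cells by Step 1.

The map $f$ is invariant under $T=\ker\chi$, which is the $2$-torus given by
$$z_1=z_0^{-1}w_0^{e'},\qquad w_1=w_0^{-1}z_0^e.$$
If an element of $T$ fixes a point of $Z$, then one of $z_0,z_1$ and one of $w_0,w_1$ equals $1$. Since $1-ee'=\pm1$, each of the four cases gives the identity. So $T$ acts freely.

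The subset $\{r,r'<\pi/2\}$ of $Z/T$ is the open bidisk $\{su+tv:0\leq s<\ell,\ 0\leq t<k\}$ in $T_{x_1}S$, and there $\bar f=\exp_{x_1}$. If $R_{u,v}(s,t)=x_1$, then
$$\ell^2+k^2=|x_1x_3|^2\leq(\ell-s)^2+(k-t)^2,$$
so $s=t=0$. Thus $x_1$ has a single preimage, near which $\bar f$ is a homeomorphism, and $\bar f$ has degree $\pm1$. It is therefore surjective on integral homology. Both manifolds are simply connected with $b_2=2$, so $\bar f$ is a homotopy equivalence.
\end{proof}

\subsection{Vector bundles over $\CC P^2\#\CC P^2$}

\begin{proof}[Proof of Theorem~\ref{thm:killing}]
Suppose the soul $S$ has a non-zero Killing field. By Lemma~\ref{lem:admissible} and Propositions~\ref{prop:split} and~\ref{prop:map}, its normal bundle $\nu$ is split. By Lemma~\ref{lem:classes}, $\nu\cong h^*\xi$ for a homotopy equivalence $h$, so $\xi$ is split. The converse was noted in Section~\ref{sec:structure}.
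\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tangent}]
A closed almost complex $4$-manifold satisfies $\chi+\sigma\equiv0\bmod4$, see \cite[Theorem~1.3]{ADG21}. So $TN$ has no complex structure for either orientation, and in particular it is not split. By Theorem~\ref{thm:killing}, the soul $S$ has finite isometry group.

Its normal bundle $\nu\cong h^*TN$ has non-zero Euler class, and hence no non-zero parallel section. This implies that the soul is unique \cite{Yi90}. The isometry group of the total space thus preserves $S$ and is compact. If it were infinite, it would contain a circle acting trivially on $S$ and non-trivially on $\nu$. Then $\nu$ would be the sum of a non-zero complex bundle and an orientable bundle of rank $0$ or $2$. This would give $TN$ a complex structure.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
A split bundle over $N$ with line bundle summands $L_i$ has $p_1=\sum c_1(L_i)^2\geq0$. So the first claim follows from Theorem~\ref{thm:killing}.

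For the second, note that $p_1(\Lambda^2_-TN)=3\sigma(N)-2\chi(N)=-2$. A compact group of isometries preserves some soul \cite[Section~6]{CG72}. This soul projects equivariantly onto $N$, so the circle acts non-trivially on it, contradicting the first claim.
\end{proof}

\section{An example using index theory}\label{sec:index}

In this section we prove Theorem~\ref{thm:vertical}. The Killing field is replaced by a single isometry which acts non-trivially on cohomology.

\begin{proposition}\label{prop:index}
Let $N'$ be a closed non-negatively curved manifold homotopy equivalent to $N$, oriented so that $\sigma(N')=2$. Let $\nu$ be a rank $4$ bundle over $N'$ with an admissible connection, such that
$$w_2(\nu)=w_2(N'),\qquad p_1(\nu)=6,\qquad e(\nu)=\pm4.$$
Then no isometry of $N'$ acting as $-1$ on $H^2(N';\ZZ)$ lifts to an automorphism of $\nu$ preserving the metric and the connection.
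\end{proposition}

\begin{proof}
The automorphisms of $\nu$ which preserve the metric and the connection and cover an isometry form a compact Lie group. They preserve the orientations of $N'$ and $\nu$, since $\sigma(N')$ and $e(\nu)$ are non-zero. The bundle $TN'\oplus\nu$ has a unique spin structure, on which a double cover $\mathcal G$ of this group acts.

Let $\mathbb S^\pm$ be the locally defined half-spinor bundles of $TN'$, and let $W$ be one of those of $\nu$. The bundles $\mathbb S^\pm\otimes W$ are globally defined, and the twisted Dirac operator $D\colon\Gamma(\mathbb S^+\otimes W)\to\Gamma(\mathbb S^-\otimes W)$ is $\mathcal G$-invariant. Its index is
$$\operatorname{ind}D=-\frac{p_1(N')}{12}+\frac{p_1(\nu)\pm2e(\nu)}{4}=-\frac12+\frac{6\pm8}{4}\in\{3,-1\}.$$

Assume for a contradiction that some $\gamma\in\mathcal G$ acts as $-1$ on $H^2(N';\ZZ)$. Every component of $\mathcal G$ contains an element of finite order. Passing to an odd power of such an element, we may assume that $\gamma$ has order $2^j$, with $j\geq1$. Its equivariant index is $\operatorname{ind}(\gamma,D)=P(\zeta)$, where $\zeta$ is a primitive $2^j$-th root of unity and $P\in\ZZ[t]$ satisfies $P(1)=\operatorname{ind}D$. The minimal polynomial of $\zeta$ takes the value $2$ at $t=1$, while $P(1)$ is odd. Hence $\operatorname{ind}(\gamma,D)\neq0$.

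On the other hand, the fixed point set of $\gamma$ in $N'$ consists of points and closed totally geodesic surfaces. Its Euler characteristic is the Lefschetz number $1-2+1=0$, and every component has non-negative Euler characteristic. So there are no isolated fixed points, and every fixed surface $F$ is flat by the Gauss--Bonnet theorem. By admissibility, the connections on $\nu$ and $W$ are flat along $F$.

We apply the Atiyah--Segal--Singer formula in its local form \cite[Chapter~6]{BGV92}, which does not require $F$ to be orientable. Let $\theta\in(0,\pi]$ be the angle by which $\gamma$ rotates the normal planes of $F$ in $N'$. Let $x$ be the Euler form of this plane bundle, taken with respect to a local orientation in which the rotation is by $+\theta$. Since $W$ is flat along $F$, the contribution of $F$ is the integral of the degree $2$ part of
$$\pm\frac{\operatorname{tr}(\gamma|_W)}{2\sinh\big((x+i\theta)/2\big)}.$$
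This is a locally constant multiple of $\cos(\theta/2)\,x$, so it vanishes pointwise if $\theta=\pi$.

If $\theta<\pi$, then $\gamma$ orients the normal bundle of $F$, and hence $F$ itself. The contribution is then a multiple of $\int_Fx=[F]\cdot[F]$. But $\gamma$ both fixes and negates the class $[F]\in H_2(N';\ZZ)$, so $[F]=0$. All contributions vanish, contradicting $\operatorname{ind}(\gamma,D)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vertical}]
Complex conjugation inverts the torus $T$ in $N=(S^3\times S^3)/T$. So $\tau$ acts as $-1$ on $H^2(N;\ZZ)\cong\operatorname{Hom}(T,S^1)$, and it preserves the orientation of $N$. Thus $B$ and its vertical tangent bundle are orientable.

Assume for a contradiction that the total space has a non-negatively curved metric, with soul $S$. Then $S$ is homotopy equivalent to $B$, so $\pi_1(S)\cong\ZZ$. By the splitting theorem \cite{CG71}, the universal cover of $S$ is a Riemannian product $N'\times\RR$, where $N'$ is closed and homotopy equivalent to $N$. A generator of $\pi_1(S)$ acts by an isometry $g$ of $N'$ and a translation of $\RR$. Like $\tau$, the map $g$ acts as $-1$ on $H^2$.

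Pull the normal bundle of $S$ back to $N'\times\RR$, and let $\nu$ be its restriction to $N'\times\{0\}$. Lemma~\ref{lem:classes} gives $w_2(\nu)=w_2(N')$, $e(\nu)=\pm4$ and $p_1(N')+p_1(\nu)=2p_1(N)$. By the signature theorem, $p_1(\nu)=6$.

The connection is admissible by Lemma~\ref{lem:admissible}. In particular its curvature vanishes on every plane containing the $\RR$-direction. So parallel transport along $\RR$ identifies the connections over the different slices $N'\times\{t\}$. Composing it with the deck transformation gives a lift of $g$ to $\nu$ which preserves the metric and the connection. This contradicts Proposition~\ref{prop:index}.
\end{proof}

\begin{thebibliography}{ADG21}

\bibitem[ADG21]{ADG21} Albanese, Michael; DeVito, Jason; Gonz\'alez-\'Alvaro, David. Examples of biquotients whose tangent bundle is not a biquotient vector bundle. arXiv:2109.14161.

\bibitem[AGZ22]{AGZ22} Amann, Manuel; Gonz\'alez-\'Alvaro, David; Zibrowius, Marcus. Vector bundles of non-negative curvature over cohomogeneity one manifolds. Adv. Math. 405 (2022), 108477.

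\bibitem[AB84]{AB84} Atiyah, Michael; Bott, Raoul. The moment map and equivariant cohomology. Topology 23 (1984), 1--28.

\bibitem[AH70]{AH70} Atiyah, Michael; Hirzebruch, Friedrich. Spin-manifolds and group actions. In: Essays on Topology and Related Topics, Springer, 1970, 18--28.

\bibitem[BK01]{BK01} Belegradek, Igor; Kapovitch, Vitali. Topological obstructions to nonnegative curvature. Math. Ann. 320 (2001), 167--190.

\bibitem[BK03]{BK03} Belegradek, Igor; Kapovitch, Vitali. Obstructions to nonnegative curvature and rational homotopy theory. J. Amer. Math. Soc. 16 (2003), 259--284.

\bibitem[BGV92]{BGV92} Berline, Nicole; Getzler, Ezra; Vergne, Mich\`ele. Heat kernels and Dirac operators. Springer, 1992.

\bibitem[BH26]{BH26} Brendle, S.; Hung, P.~K. A metric on $S^2\times S^2$ with positive sectional curvature. arXiv:2608.19068.

\bibitem[Ch73]{Ch73} Cheeger, Jeff. Some examples of manifolds of nonnegative curvature. J. Differential Geom. 8 (1973), 623--628.

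\bibitem[CE75]{CE75} Cheeger, Jeff; Ebin, David. Comparison theorems in Riemannian geometry. North-Holland, 1975.

\bibitem[CG71]{CG71} Cheeger, Jeff; Gromoll, Detlef. The splitting theorem for manifolds of nonnegative Ricci curvature. J. Differential Geom. 6 (1971), 119--128.

\bibitem[CG72]{CG72} Cheeger, Jeff; Gromoll, Detlef. On the structure of complete manifolds of nonnegative curvature. Ann. of Math. 96 (1972), 413--443.

\bibitem[tD87]{tD87} tom Dieck, Tammo. Transformation groups. De Gruyter, 1987.

\bibitem[DW59]{DW59} Dold, Albrecht; Whitney, Hassler. Classification of oriented sphere bundles over a $4$-complex. Ann. of Math. 69 (1959), 667--677.

\bibitem[GoZ21]{GZ21} Gonz\'alez-\'Alvaro, David; Zibrowius, Marcus. The stable converse soul question for positively curved homogeneous spaces. J. Differential Geom. 119 (2021), 261--307.

\bibitem[GW14]{GW14} Grove, Karsten; Wilking, Burkhard. A knot characterization and $1$-connected nonnegatively curved $4$-manifolds with circle symmetry. Geom. Topol. 18 (2014), 3091--3110. Sections are numbered as in arXiv:1304.4827.

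\bibitem[GZ00]{GZ00} Grove, Karsten; Ziller, Wolfgang. Curvature and symmetry of Milnor spheres. Ann. of Math. 152 (2000), 331--367.

\bibitem[GZ11]{GZ11} Grove, Karsten; Ziller, Wolfgang. Lifting group actions and nonnegative curvature. Trans. Amer. Math. Soc. 363 (2011), 2865--2890.

\bibitem[HK89]{HK89} Hsiang, Wu-Yi; Kleiner, Bruce. On the topology of positively curved $4$-manifolds with symmetry. J. Differential Geom. 29 (1989), 615--621.

\bibitem[LT10]{LT10} Lytchak, Alexander; Thorbergsson, Gudlaugur. Curvature explosion in quotients and applications. J. Differential Geom. 85 (2010), 117--139.

\bibitem[OW94]{OW94} \"Ozaydin, Murad; Walschap, Gerard. Vector bundles with no soul. Proc. Amer. Math. Soc. 120 (1994), 565--567.

\bibitem[Pe91]{Pe91} Perelman, Grigori. Alexandrov's spaces with curvatures bounded from below II. Preprint, 1991.

\bibitem[Pt07]{Pt07} Petrunin, Anton. Semiconcave functions in Alexandrov's geometry. Surv. Differ. Geom. 11 (2007), 137--201.

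\bibitem[Ri78]{Ri78} Rigas, A. Geodesic spheres as generators of the homotopy groups of $O$, $BO$. J. Differential Geom. 13 (1978), 527--545.

\bibitem[SY94]{SY94} Searle, Catherine; Yang, DaGang. On the topology of non-negatively curved simply connected $4$-manifolds with continuous symmetry. Duke Math. J. 74 (1994), 547--556.

\bibitem[Sh26]{Sh26} Shen, Wen. Nonnegative curvature on vector bundles over $\CC P^3$ and its blow-up. arXiv:2609.06659.

\bibitem[Ta03]{Ta03} Tapp, Kristopher. Conditions for nonnegative curvature on vector bundles and sphere bundles. Duke Math. J. 116 (2003), 77--101.

\bibitem[To02]{To02} Totaro, Burt. Cheeger manifolds and the classification of biquotients. J. Differential Geom. 61 (2002), 397--451.

\bibitem[Wi15]{Wi15} Wiemeler, Michael. Torus manifolds and non-negative curvature. J. Lond. Math. Soc. 91 (2015), 667--692.

\bibitem[Yi90]{Yi90} Yim, Jin-Whan. Space of souls in a complete open manifold of nonnegative curvature. J. Differential Geom. 32 (1990), 429--455.

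\end{thebibliography}

\end{document}
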